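\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\title{On the chattering of optimal potentials in elliptic control problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study optimal potentials for a Schr\"odinger equation with pointwise bounds on the control and a cost of tracking type. We show that $BV$ is not their regularity class, even for constant data. In every dimension, the total variation is infinite near every nondegenerate junction between the bang-bang region and the region where the target is attained, while some fractional differentiability is always retained. Near a flat junction point the interface is a $C^{1,\gamma}$ hypersurface, on which infinitely many switching hypersurfaces accumulate geometrically. For small diffusion, in any $C^2$ domain and for an open set of data, this describes the whole optimal potential, whose $L^1$ modulus of continuity is then of exact order $h|\log h|$. The proofs rest on a regularity theory for a two-phase free boundary problem of fourth order with non-homogeneous blow-ups.
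\end{abstract}

\section{Introduction}

We are concerned with the optimal control problem
\begin{equation}\label{cost}
\min\int_\Om\big[j(x,u)+\psi(m)\big]\,dx,
\end{equation}
where $\Om\subset\R^N$ is bounded and open, and the state $u$ depends on the potential $m\ge0$ through
\begin{equation}\label{state}
-\Delta u+mu=f\ \text{ in }\Om,\qquad u\in H^1_0(\Om).
\end{equation}
Optimal potentials $\hat m$ often jump, and the basic regularity question is whether they belong to $BV$. Buttazzo, Casado-D\'iaz and Maestre \cite{BCM} proved, under a monotonicity condition on the convex function $\psi$, that $\hat m\hat u\hat z\in BV(\Om)$, where $\hat u$ is the optimal state and $\hat z$ the adjoint state. Hence $\hat m$ is locally $BV$ outside $\{\hat u\hat z=0\}$. The behavior on this set, whose role is stressed again in \cite{BCM2}, was left open. It is decisive for the plain constraint
\begin{equation}\label{box}
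\psi=0\ \text{ on }[\alpha,\beta],\qquad\psi=+\infty\ \text{ elsewhere},
\end{equation}
because then every jump of $\hat m$ lies in $\{\hat u\hat z=0\}$. For a class of bilinear problems with a cost that is monotone in the state, Ferreri, Mazari-Fouquer and Prunier \cite{FMP} have shown that optimal controls are bang-bang, and that their interfaces are smooth in the plane and, in the penalized case, outside a set of codimension two.

Here we treat \eqref{box} with costs of tracking type, such as $j(x,u)=\frac12|u-u_d(x)|^2$, which are not monotone. There may now be a \emph{singular region} $K$, where $\hat u=u_d$ and $\alpha<\hat m<\beta$. It lies in the open set
$$D=\{x\in\Om:\ \alpha u_d<f+\Delta u_d<\beta u_d\}.$$
We answer the $BV$ question in the negative, and we determine the structure that occurs instead. The following statements hold in every dimension.
\begin{itemize}
\item Every optimal potential has some fractional Sobolev regularity locally in $D$. But it has infinite variation near \emph{every} point of $D\cap\partial K$, where its $L^1$ modulus of continuity is at least $c\,h|\log h|$. Nothing is assumed on $\partial K$.
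\item If one blow-up at a point of $D\cap\partial K$ is a one-dimensional half-space solution, then $\partial K$ is a $C^{1,\gamma}$ hypersurface nearby. The potential switches between $\alpha$ and $\beta$ across infinitely many disjoint hypersurfaces, which converge to $\partial K$ in $C^1$ and approach it geometrically.
\item For small diffusion, in any $C^2$ domain and for an open set of data, the singular region is nonempty and all its boundary points are of this kind. We obtain a complete description of $\hat m$, which belongs to $W^{s,1}(\Om)$ for all $s<1$ and not to $BV(\Om)$.
\end{itemize}
For arbitrary data we do not prove that most points of $\partial K$ have a one-dimensional blow-up; see Remark \ref{open}.

The optimality system is a perturbation of the free boundary problem
\begin{equation}\label{model}
\Delta^2z=-\la_+1_{\{z>0\}}+\la_-1_{\{z<0\}},\qquad\la_\pm>0.
\end{equation}
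For $N=1$ this is the equation of Fuller's problem \cite{Ful}, and it also appears in the work of Berkovitz and Pollard \cite{BP}. For ordinary differential equations it is classical that a singular arc of second order cannot be reached by a single jump of the control \cite{KKM}, and that the resulting \emph{chattering} is stable \cite{Kup,ZB}. Our results are the counterparts of these facts in several variables. To our knowledge, earlier work on equations like \eqref{model} concerns the compactness of supports, obtained by energy methods \cite{Ber}, and the oscillation of one-dimensional or radial solutions (see for instance \cite{GMP}). For a parabolic problem with a scalar boundary control, Christof \cite{Chr} constructed a particular target that produces infinitely many switchings in time.

Equation \eqref{model} has no comparison principle, and its half-space solutions are not homogeneous. We use an improvement of flatness in integral norms, a scheme applied to the biharmonic obstacle problem by Aleksanyan \cite{Ale}, following Andersson. In our case the linearized operator is $\Delta^2+\mu$, where $\mu$ is a scale-critical measure carried by infinitely many parallel hyperplanes. A symplectic identity shows that its characteristic exponents are $-1,0,3,4$. The first two are excluded by the energy, and the other two come from symmetries of the problem.

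Section \ref{S2} fixes the notation. In Section \ref{S3} we study a system of the type \eqref{model} with variable coefficients. Section \ref{S4} applies the results to optimal potentials, and Section \ref{S5} contains examples.

\section{Notation}\label{S2}

\begin{itemize}
\item We write $x=(x',x_N)$, $B_r=B_r(0)$, and $[\,\cdot\,]_\gamma$ for the H\"older seminorm. A norm $\|\cdot\|$ without subscript is that of $L^2(B_1)$. Cubes have sides parallel to the axes. The positive constants $c,C$ may change from line to line.
\item The $L^1$ modulus of continuity of a bounded function $\varphi$ on an open set $E$ is
$$\omega_E(\varphi,h)=\sum_{l=1}^N\int_E|\varphi(x+he_l)-\varphi(x)|\,dx .$$
If $E$ is bounded and $\varphi$ is $BV$ near $\overline E$, then $\omega_E(\varphi,h)=O(h)$. If $\omega_E(\varphi,h)=O(h^s)$ with $s\le1$, then $\varphi\in W^{s',1}_{loc}(E)$ for $0<s'<s$.
\item For a pair of functions $U=(z,y)$ and for a function $F$ of one variable we set
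$$U_{x,r}=\big(r^{-4}z(x+r\,\cdot),\ r^{-2}y(x+r\,\cdot)\big),\qquad F^\tau(t)=\tau^{-4}F(\tau t).$$
\end{itemize}
We often use that the Laplacian of a $W^{2,p}$ function vanishes a.e.\ on the zero set of the function.

\section{Fourth order problems with a discontinuous term}\label{S3}

Fix $\gamma\in(0,1)$ and $L\ge1$. On an open set $D\subset\R^N$ we are given coefficients
$$\Lambda=(a,\la_+,\la_-)\in C^{0,\gamma}\big(D;[1/L,L]^3\big),\qquad b\in L^\infty(D),$$
and we put $\delta=[\Lambda]_\gamma+\|b\|_{L^\infty}$.

\begin{Def}
A \emph{solution} in $D$ is a pair $U=(z,y)$, of class $W^{2,p}_{loc}(D)$ for all $p<\infty$, such that a.e.\ in $D$
\begin{equation}\label{sys}
\begin{cases}
\Delta z=ay+bz,\qquad\Delta y=-w+by,\\
-\la_-\le w\le\la_+,\qquad w=\pm\la_\pm\ \text{ on }\{\pm z>0\}.
\end{cases}
\end{equation}
We denote by $S$ the closure of $\{z\ne0\}$ in $D$, and set
$$K=D\setminus S,\qquad\Gamma=S\cap\{z=0\},\qquad\Sigma=\Gamma\cap\{\nabla z=0\}.$$
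\end{Def}

Note that $D\cap\partial K\subset\Sigma$, and that $y=w=0$ a.e.\ on $\{z=0\}$. For $r\le1$ the pair $U_{x,r}$ is again a solution, with $\delta$ replaced by a number not larger than $r^\gamma\delta$.

Our first result holds for all solutions.

\begin{Thm}\label{Tgen}
Let $U$ be a solution in $D$ and let $B\Subset D$ be a ball.
\begin{itemize}
\item[(i)] There are $s,C>0$ such that $|\{x\in B:\dist(x,\Gamma)\le h\}|\le Ch^s$ for all small $h>0$.
\item[(ii)] If $B$ meets $\partial K$, there is $c>0$ such that $\omega_B(1_{\{\pm z>0\}},h)\ge c\,h|\log h|$ for all small $h>0$.
\end{itemize}
\end{Thm}

Next we describe the model solutions. Let $\Lambda$ be constant and $b=0$. A \emph{profile} for $\Lambda$ is a function $F$ with support $[0,\infty)$ such that $(F,F''/a)$ is a solution in $\R$. The corresponding \emph{planar solutions} are
$$P_{F,\nu,s}(x)=(F,F''/a)(\nu\cdot x-s),\qquad|\nu|=1,\ s\in\R.$$
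The following is a form of the classical solution of Fuller's problem \cite{Ful,ZB}. We include a short proof.

\begin{Pro}\label{Pprof}
For each constant $\Lambda$ there is a profile $F$. Its positive zeros are simple and form an increasing sequence $(t_k)_{k\in\mathbb Z}$. There is $\kappa>1$, depending only on $\la_+/\la_-$, such that
$$F(\kappa t)=\kappa^4F(t),\qquad t_{k+2}=\kappa t_k.$$
If $(z,z''/a)$ is a solution in $(-\infty,T)$, with $0<T\le\infty$ and $\inf\supp z=0$, then $z$ is the restriction of $F^\tau$ for some $\tau>0$.
\end{Pro}

The main result of this section says that the whole structure of a planar solution, with its infinitely many nodal hyperplanes, is stable.

\begin{Thm}\label{Tflat}
There is $\delta_0=\delta_0(N,L,\gamma)>0$ with the following property. Let $U$ be a solution in $B_1$ and $F$ a profile for $\Lambda(0)$, with
$$\delta\le\delta_0,\qquad\|U-P_{F,e_N,0}\|\le\delta_0.$$
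Then on $B'=\{|x'|<1/8\}$ there are functions $g\in C^{1,\gamma}$ and $g_k\in C^1$, with
$$-\tfrac18<g<\dots<g_2<g_1<\tfrac18,\qquad g_1>\delta_0,\qquad|\nabla g_k|\le1,$$
such that the following holds for $x'\in B'$.
\begin{itemize}
\item[(a)] $z(x)=0$ for $-1/8<x_N\le g(x')$. In the range $g(x')<x_N\le g_1(x')$, the function $z$ vanishes exactly on the graphs of the $g_k$, and $\partial_Nz\ne0$ there.
\item[(b)] $g_k\to g$ in $C^1(B')$, and $(g_k-g)/(g_{k+2}-g)$ converges uniformly to the constant $\kappa$ associated with $\Lambda(x',g(x'))$.
\item[(c)] Let $x_0=(x',g(x'))$ and let $\nu_{x_0}$ be the upward normal to the graph of $g$ at $x_0$. There is a profile $F_{x_0}$ for $\Lambda(x_0)$ such that
$$\|U_{x_0,r}-P_{F_{x_0}^r,\nu_{x_0},0}\|\le r^\gamma\qquad\text{for }0<r\le1/4.$$
\end{itemize}
\end{Thm}

\begin{Rem}\label{Rflat}
We call $x_0\in D\cap\partial K$ a \emph{flat point} if, for some $r_i\to0$ and some unit vector $\nu$, the pairs $U_{x_0,r_i}$ converge in $L^2(B_1)$ to a function of $\nu\cdot x$ that vanishes for $\nu\cdot x<0$. By property (C) below and Proposition \ref{Pprof}, the limit is a planar solution. Thus Theorem \ref{Tflat} applies after a rotation and a rescaling. By (c), flat points form a relatively open subset of $\partial K$. By (b), all but $O(|\log h|)$ of the graphs lie within distance $h$ of $\partial K$. Hence, in a small ball $B$ about a flat point,
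\begin{equation}\label{upper}
|\{x\in B:\dist(x,\Gamma)\le h\}|\le Ch|\log h|.
\end{equation}
\end{Rem}

We turn to the proofs. The first lemma is a local energy argument in the spirit of \cite{Ber}.

\begin{Lem}\label{Lcore}
There is $c_0=c_0(N,L)>0$ such that every solution in $B_1$ with $\delta\le1$ and $\|U\|\le c_0$ vanishes in $B_{1/2}$.
\end{Lem}

\begin{proof}
Let $M=\|U\|\le1$. By \eqref{sys},
\begin{equation}\label{green}
y\Delta z-z\Delta y=ay^2+wz\ge(y^2+|z|)/L.
\end{equation}
For a cut-off function $\eta\ge0$ this gives
\begin{equation}\label{loc}
\int\eta\,(y^2+|z|)\le-L\int y\,(2\nabla\eta\cdot\nabla z+z\Delta\eta).
\end{equation}
The first equation yields $\|z\|_{H^2(B_{7/8})}\le CM$, so \eqref{loc} implies $\|z\|_{L^1(B_{3/4})}\le CM^2$. By the Gagliardo--Nirenberg inequality, with $\sigma=2/(N+4)$,
$$\|z\|_{H^1(B_{3/4})}\le C\|z\|_{H^2(B_{3/4})}^{1-\sigma}\|z\|_{L^1(B_{3/4})}^\sigma\le CM^{1+\sigma}.$$
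A second use of \eqref{loc} gives $\int_{B_{1/2}}y^2\le CM^{2+\sigma}$. Hence $\|U_{0,1/2}\|\le C\|U\|^{1+\sigma/2}$. If $\|U\|$ is small, iteration shows that $\|U_{0,2^{-k}}\|\to0$, so $U(0)=0$. We apply this to $U_{x,1/2}$ for each $x\in B_{1/2}$.
\end{proof}

Interior $W^{2,p}$ estimates, weak$^*$ compactness of the functions $w$, and Lemma \ref{Lcore} give the following compactness property.
\begin{itemize}
\item[(C)] Let $U_i$ be solutions in $B_1$, bounded in $L^2$, with $\delta_i\to0$. A subsequence converges in $C^1_{loc}(B_1)$ to a solution $U$ with $\delta=0$. Every compact subset of $K(U)$ lies in $K(U_i)$ for large $i$. Hence a limit in $B_1$ of points of $S(U_i)$, or of $\Sigma(U_i)$, belongs to $S(U)$, or to $\Sigma(U)$, respectively.
\end{itemize}

\begin{Lem}\label{Lgrowth}
Let $U$ be a solution in $D$, let $B\Subset D$, and set $M(x,r)=\sup_{B_1}|U_{x,r}|$. There are $\theta\in(0,1/2)$ and $C,r_0>0$ such that, for $x\in B$ and $r\le r_0$,
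\begin{equation}\label{doub}
M(x,r)\le C\big(M(x,\theta r)+1\big).
\end{equation}
If moreover $z$ vanishes on at least half of $B_{r/4}(x)$, then $M(x,r)\le C$.
\end{Lem}

\begin{proof}
We omit $x$ from the notation. Let $\mathcal Q$ be the space of pairs $(p,\Delta p/a(x))$, with $p$ a biharmonic polynomial of degree at most $4$. Let $e(r)$ be the distance in $L^\infty(B_1)$ from $U_{x,r}$ to $\mathcal Q$, attained at $Q$. The pair $(v_1,v_2)=U_{x,r}-Q$ satisfies
$$|\Delta v_1-a(x)v_2|+|\Delta v_2|\le C(1+r^\gamma M(r)).$$
Solving two Dirichlet problems, we write it as a pair bounded by $C(1+r^\gamma M(r))$ plus a pair $(H,\Delta H/a(x))$ with $H$ biharmonic. Taylor's formula of order four for $H$ gives, for $\theta\le1/2$,
\begin{equation}\label{it1}
e(\theta r)\le C_1\theta\,e(r)+C_2\big(1+r^\gamma M(r)\big).
\end{equation}
Here $C_1\ge1$ does not depend on $\theta$, while $C_2$ does. The map $Q\mapsto Q_{0,\theta}$ does not decrease the size of any coefficient. So, after enlarging the constants,
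\begin{equation}\label{it2}
M(r)\le C_1M(\theta r)+C_2\,e(r).
\end{equation}
Fix $\theta=1/(4C_1^2)$. Given $0<\sigma\le1/(2C_2)$, choose $r_0$ with $C_2r_0^\gamma\le C_1\theta\sigma$. Then choose $A\ge4C_2$ such that
\begin{equation}\label{it3}
e(r)\le A+\sigma M(r)
\end{equation}
for $\theta r_0\le r\le r_0$ and all $x\in B$. If \eqref{it3} holds at some $r\le r_0$, then \eqref{it2} gives $M(r)\le2C_1M(\theta r)+2C_2A$, and \eqref{it1} gives
$$e(\theta r)\le C_1\theta A+C_2+2C_1\theta\sigma M(r)\le3C_1\theta A+C_2+\sigma M(\theta r)\le A+\sigma M(\theta r).$$
Thus \eqref{it3} and \eqref{doub} hold for all $r\le r_0$.

In the last statement, $|Q|\le e(r)$ on a subset of $B_1$ of measure at least $|B_{1/4}|/2$. The Remez inequality for polynomials then gives $M(r)\le C_3e(r)$, with $C_3=C_3(N)$. It suffices to take $\sigma\le1/(2C_3)$ in \eqref{it3}.
\end{proof}

\begin{Lem}\label{Lsign}
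Let $U$ be a solution with $\delta=0$ in a ball $B$ of center $\bar x$. Assume $U(\bar x)=0$ and $z\not\equiv0$. Then $B\cap\overline{\{z>0\}}\cap\overline{\{z<0\}}$ contains a point where $(U,\nabla U)\ne0$.
\end{Lem}

\begin{proof}
Suppose not, and let $O=B\setminus\overline{\{z<0\}}$. A point of $B\cap\partial O$ lies in $\overline{\{z<0\}}$, and it also lies in $\overline{\{z>0\}}$ or in $\overline K$. In both cases $U$ and $\nabla U$ vanish there. Therefore $1_OU\in W^{2,p}_{loc}(B)$ and $\Delta(1_OU)=1_O\Delta U$.

Since $w\ge0$ a.e.\ in $O$, the function $1_Oy$ is superharmonic. It vanishes at $\bar x$, so its means on spheres centered at $\bar x$ are nonpositive. Now $z^+=1_Oz$ satisfies $\Delta z^+=a1_Oy$ and $z^+(\bar x)=0$. Its spherical means are then nonpositive too, and $z^+\equiv0$. In the same way $z^-\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgen}]
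(i) Take a ball $B^*$ with $B\Subset B^*\Subset D$. We claim that there is $c>0$ such that, for $x\in S\cap B^*$ and $r\le c$, the ball $B_r(x)$ contains a ball of radius $cr$ on which $z\ne0$.

Otherwise, take counterexamples $x_i,r_i$ for $c=1/i$, and set $V_i=U_{x_i,r_i}/M(x_i,r_i)$. By Lemma \ref{Lcore}, $M(x_i,r)$ is bounded below for small $r$. So $\Delta V_i$ is bounded, and by \eqref{doub} $\sup_{B_\theta}|V_i|$ is bounded below. A subsequence converges locally uniformly to a pair $(z_*,y_*)\not\equiv0$ with $\Delta z_*=a_*y_*$, $a_*>0$. Thus $z_*\not\equiv0$, which contradicts the choice of $x_i,r_i$.

By the claim there is an integer $n$ such that, when a small cube is divided into $n^N$ equal cubes, one of them misses $\Gamma\cap B^*$. This set is then covered by $C(n^N-1)^k$ cubes of side $n^{-k}$, for every $k$. This proves (i).

\smallskip
(ii) We treat $\chi=1_{\{z>0\}}$, the other sign being symmetric. To tell the scales apart we use
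$$\rho=|z|^{1/4}+|\nabla z|^{1/3}+|y|^{1/2}+|\nabla y|.$$
The corresponding function for $U_{x,r}$ is $r^{-1}\rho(x+r\,\cdot)$. Call a ball $B_r(x)\subset B$ \emph{balanced} if $z$ vanishes on exactly half of $B_{r/4}(x)$.

\emph{Step 1. For each small $r$ there are at least $cr^{1-N}$ disjoint balanced balls.} Since $B$ meets $\partial K$, it contains balls $B_d(p)\subset K$ and $B_d(q)\subset\{z\ne0\}$. Let $r<d/2$, and let $\xi\perp q-p$ with $|\xi|<d/2$. By continuity, the segment from $p+\xi$ to $q+\xi$ contains the center of a balanced ball of radius $r$. We let $\xi$ run through a maximal $2r$-separated set.

\emph{Step 2. There is $\sigma\in(0,1)$ such that each balanced ball of radius $r\le\sigma$ contains a cube $Q$ on which $\sigma r\le\rho\le r/\sigma$, and $Q$ contains cubes $Q_\pm\subset\{\pm z>0\}$ of side $\sigma r$.} Otherwise, take counterexamples $B_{r_i}(x_i)$ for $\sigma=1/i$. By Lemma \ref{Lgrowth} and (C), a subsequence of $U_{x_i,r_i}$ converges in $C^1_{loc}(B_1)$ to a solution $U_*$ with $\delta=0$. The ball $\overline B_{1/4}$ contains a zero $\bar x$ of $U_*$ and a point of $S(U_*)$. Lemma \ref{Lsign} in $B_{3/4}(\bar x)$ provides a point where $\rho_*>0$ and near which $z_*$ takes both signs. A small cube about this point gives a contradiction for large $i$.

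\emph{Step 3.} Let $h\le\sigma r/4$, and let $Q'$ be the cube concentric with $Q_+$ and of half its side. By at most $Cr/h$ translations of the form $\pm he_l$, monotone in each coordinate, we can move $Q'$ into $Q_-$ without leaving $Q$. The triangle inequality gives $|Q'|\le C(r/h)\,\omega_Q(\chi,h)$, that is,
$$\omega_Q(\chi,h)\ge c\,h\,r^{N-1}.$$
By Step 1, the set $B\cap\{\sigma r\le\rho\le r/\sigma\}$ contributes at least $ch$ to $\omega_B(\chi,h)$. For $r=\sigma^{3k}$ these sets are disjoint, and at least $c|\log h|$ values of $k$ are admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pprof}]
The equation is $z''''=-aw$. Suppose that two solutions vanish near $-\infty$ and have the same values of $z,z'$ at a point $t_*$. Then they agree on $(-\infty,t_*]$, because their difference $v$ satisfies
$$\int_{-\infty}^{t_*}(v'')^2=-a\int_{-\infty}^{t_*}(w_1-w_2)\,v\le0.$$

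Let $z$ be a solution in $(-\infty,T)$ with $\inf\supp z=0$. Comparison with the zero solution shows that its positive zeros are simple. They accumulate at $0$: if $z$ had a strict sign on some interval $(0,t)$, four integrations would give it the opposite sign. Let $t_0<t_1<t_2$ be consecutive zeros, and define $\kappa>0$ by $\kappa^3=z'(t_2)/z'(t_0)$. By the uniqueness property,
$$z(t)=\kappa^4z\big(t_0+(t-t_2)/\kappa\big)\qquad\text{for }t\le t_2.$$
Comparing supports we get $t_2=\kappa t_0$. So $\kappa>1$, and $z(t)=\kappa^4z(t/\kappa)$ for $t\le t_2$. This relation extends $z|_{(-\infty,t_2]}$ to a profile $F$. The forward Cauchy problem has a unique solution as long as the zeros are simple, so $z=F$ on $(-\infty,T)$.

Given two profiles, we can dilate one of them so that they have positive zeros with equal derivatives. The same argument then shows that they coincide. Multiplying $F$ by a constant shows that $\kappa$ depends only on $\la_+/\la_-$.

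For existence, minimize $\int_{-1}^1\big[(z'')^2/(2a)+\la_+z^++\la_-z^-\big]$ under the conditions $z(-1)=z'(\pm1)=0$, $z(1)=\ep>0$. The minimizer is a nonzero solution, and it tends to $0$ in $H^2$ as $\ep\to0$. For small $\ep$ it vanishes on $(-1/2,1/2)$, by Lemma \ref{Lcore}. We restrict it to $[0,1)$, extend it by zero to the left, and translate it.
\end{proof}

Since $|F''''|\le L^2$, property (C) shows that a sequence of profiles for $\Lambda_i\to\Lambda$ has a subsequence converging in $C^3_{loc}$ to a profile for $\Lambda$. By uniqueness up to dilation, the set of profiles for $\Lambda$ is compact in $C^3_{loc}$ and depends continuously on $\Lambda$. Using dilations once more, we find constants depending only on $L$ such that, for $t>0$,
\begin{equation}\label{unif}
|F^{(l)}(t)|\le Ct^{4-l}\quad(l\le4),\qquad\frac{|F(t)|}{t^4}+\frac{|F'(t)|}{t^3}\ge c,\qquad1+c\le\frac{t_{k+1}}{t_k}\le C.
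\end{equation}

We now compare a solution $U$ in $B_1$, with $\delta\le1$, and a planar solution $P=(Z,Y)$ for $\Lambda(0)$. Put $W(s)=\la_+(0)1_{\{s>0\}}-\la_-(0)1_{\{s<0\}}$ and $v=z-Z$. Then
\begin{equation}\label{diff}
\Delta v-f_1=a(0)(y-Y),\qquad\Delta(\Delta v-f_1)=-a(0)\big(W(z)-W(Z)\big)+f_2,
\end{equation}
where $\|f_1\|+\|f_2\|\le C\delta(1+\|U\|)$. We test the second equation with $\eta^4v$, where $\eta$ is a cut-off function. Since $W$ is nondecreasing,
$$\int\eta^4|\Delta v|^2\le C\int_{B_1}\big(\eta^2|\nabla v|^2+v^2+f_1^2+f_2^2\big).$$
The gradient term is absorbed by means of $\int\eta^2|\nabla v|^2\le\int\eta^2|v\Delta v|+C\|v\|^2$. We obtain
\begin{equation}\label{cacc}
\|z-Z\|_{H^2(B_{1/2})}+\|y-Y\|_{L^2(B_{1/2})}\le C\|z-Z\|+C\delta(1+\|U\|).
\end{equation}

The next lemma concerns the linearized problem. Given a profile $F$, we write $t=x_N$ and define
$$\mu=a(\la_++\la_-)\sum_{k\in\mathbb Z}\frac{\delta_{t_k}}{|F'(t_k)|},$$
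where $\delta_{t_k}$ is a Dirac mass. We also write $\mu$ for the measure $dx'\otimes\mu$.

\begin{Lem}\label{Llin}
Let $v\in H^2(B_{1/2})$ vanish for $t<0$ and satisfy $\Delta^2v+v\mu=0$ in the sense of distributions in $B_{1/2}\cap\{t>0\}$. Then there are $A_0,A_N\in\R$ and $A'\in\R^{N-1}$ such that
\begin{equation}\label{exp}
v(x)=(A_0+A'\cdot x')F'(t)+A_N\big(tF'(t)-4F(t)\big)+O(|x|^5)\qquad\text{as }x\to0.
\end{equation}
\end{Lem}

\begin{proof}
\emph{Step 1: tangential regularity.} Let $\varphi\in H^2$ have compact support in $B_{1/2}$ and vanish for $t<0$. By \eqref{unif}, the trace inequality on the intervals $(t_k/2,t_k)$, and Hardy's inequality,
$$\int\varphi^2d\mu\le C\int\big(t^{-4}\varphi^2+t^{-2}|\partial_t\varphi|^2\big)\le C\int|\partial_t^2\varphi|^2.$$
Such a $\varphi$ is an $H^2$ limit of smooth functions supported in $\{t>0\}$, so it is an admissible test function. Taking $\varphi=\eta^4v$ and using $\mu\ge0$, we bound the local $H^2$ norm of $v$ by its $L^2$ norm, as in \eqref{cacc}. The same estimate applies to difference quotients in $x'$. By induction, all derivatives of $v$ in $x'$ belong to $H^2_{loc}(B_{1/2})$ and solve the same equation. Hence $x'\mapsto v(x',\cdot)$ is smooth from $\{|x'|\le1/4\}$ into $H^2(-1/4,1/4)$. For each such $x'$,
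\begin{equation}\label{ode}
\mathcal Lv:=\partial_t^4v+v\mu=-2\Delta_{x'}\partial_t^2v-\Delta_{x'}^2v\qquad\text{in }(0,1/4).
\end{equation}

\emph{Step 2: the kernel of $\mathcal L$.} The solutions of $\mathcal L\phi=0$ in $(0,\infty)$ are piecewise cubic and form a space of dimension four. This space is invariant under $T\phi(t)=\phi(\kappa t)$. Differentiating the equation for $F$ gives $F^{(5)}=-F'\mu$. Since also $F\mu=0$, the space contains
$$\phi_3=F',\qquad\phi_4=tF'-4F,$$
which are eigenfunctions of $T$ with eigenvalues $\kappa^3$ and $\kappa^4$. The form
$$[\phi,\zeta]=\phi'''\zeta-\phi''\zeta'+\phi'\zeta''-\phi\zeta'''$$
satisfies $[\phi,\zeta]'=\zeta\mathcal L\phi-\phi\mathcal L\zeta$. On the kernel it is therefore constant and nondegenerate, and $[T\phi,T\zeta]=\kappa^3[\phi,\zeta]$. It follows that $T$ and $\kappa^3T^{-1}$ have the same eigenvalues. So the remaining eigenvalues of $T$ are $1$ and $\kappa^{-1}$. We obtain a basis $\phi_d$, $d\in\{-1,0,3,4\}$, with
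$$\phi_d(\kappa t)=\kappa^d\phi_d(t),\qquad|\phi_d^{(l)}(t)|\le Ct^{d-l}\quad(l\le3).$$
Moreover $[\phi_d,\phi_{d'}]\ne0$ exactly when $d+d'=3$.

\emph{Step 3: the inhomogeneous equation.} Let $\sigma\in\{7/2,5\}$, and suppose that on $(0,1/4)$
$$\mathcal L\phi=G,\qquad\phi(0)=0,\qquad\|\phi\|_{H^2}\le1,\qquad\int_{t/2}^t|G|\le t^{\sigma-3}.$$
For $l\le3$ we have $\phi^{(l)}=\sum_dc_d(t)\phi_d^{(l)}$, where $c_d=[\phi,\phi_{3-d}]/[\phi_d,\phi_{3-d}]$. Then $|c_d'|\le Ct^{3-d}|G|$. The $c_d$ are bounded on $(1/8,1/4)$, because $\phi''''$ has bounded mass there. We sum over dyadic intervals. For $d<\sigma$ we get $c_d(t)=c_d(0)+O(t^{\sigma-d})$ with $|c_d(0)|\le C$, and for $d>\sigma$ we get $c_d(t)=O(t^{\sigma-d})$. Since $\phi(t)\to0$ as $t\to0$, we must have $c_{-1}(0)=c_0(0)=0$. Therefore
\begin{equation}\label{odeexp}
\phi^{(l)}(t)=\sum_{3\le d<\sigma}c_d(0)\,\phi_d^{(l)}(t)+O(t^{\sigma-l}),\qquad l\le3,
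\end{equation}
with constants independent of $\phi$.

\emph{Step 4.} Let $\tilde v$ be $v$ or any of its derivatives in $x'$. The right-hand side of \eqref{ode} for $\tilde v$ is bounded in $L^2(0,1/4)$, uniformly in $x'$. So Step 3 applies with $\sigma=7/2$, and gives $|\tilde v|\le Ct^3$ and $|\partial_t^2\tilde v|\le Ct$. This holds for every such $\tilde v$. The right-hand sides are therefore $O(t)$, and \eqref{odeexp} holds with $\sigma=5$. In particular,
$$v(0,t)=A_0\phi_3+A_N\phi_4+O(t^5),\qquad\nabla_{x'}v(0,t)=A'\phi_3+O(t^4).$$
Since $v(x',t)=v(0,t)+x'\cdot\nabla_{x'}v(0,t)+O(|x'|^2t^3)$, we obtain \eqref{exp}.
\end{proof}

\begin{Lem}\label{Limp}
There is $\ep_0=\ep_0(N,L,\gamma)>0$ with the following property. Let $U$ be a solution in $B_1$ with $0\in\Sigma$, and let $F$ be a profile for $\Lambda(0)$. Assume that, for some $\ep>0$,
$$\|U-P_{F,\nu,s}\|\le\ep\le\ep_0,\qquad\delta\le\ep_0\ep,\qquad|s|\le1.$$
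Then there are $\theta\in[\ep_0,1/8]$ and $\tilde P=P_{F^\tau,\tilde\nu,\tilde s}$ such that
$$\|(U-\tilde P)_{0,\theta}\|\le\theta^\gamma\ep,\qquad|\tilde s|\le\theta,\qquad|\log\tau|+|\tilde\nu-\nu|+|\tilde s-s|\le\ep/\ep_0.$$
\end{Lem}

\begin{proof}
Suppose that for $\ep_0=1/i$ there are counterexamples $U_i$, $\ep_i$ and $(Z_i,Y_i)=P_{F_i,\nu_i,s_i}$. After rotations, $\nu_i=e_N$. Along a subsequence, $\Lambda_i(0)\to\Lambda$, $F_i\to F$, $s_i\to s$, and $U_i\to P_{F,e_N,s}$ in $C^1_{loc}$. By (C), the origin lies in the set $\Sigma$ of the limit. Hence $s=0$.

By \eqref{cacc}, a subsequence of $v_i=(z_i-Z_i)/\ep_i$ converges to some $v$, weakly in $H^2(B_{1/2})$ and strongly in $H^1(B_{1/2})$. By (C), $v=0$ for $t<0$. We claim that
\begin{equation}\label{meas}
\ep_i^{-1}a_i(0)\big(W_i(z_i)-W_i(Z_i)\big)\to v\mu\qquad\text{in }\mathcal D'(B_{1/2}\cap\{t>0\}).
\end{equation}
On a compact set where $F(t)\ne0$, the left-hand side vanishes for large $i$. Consider then a test function $\varphi$ supported in a small cube centered on $\{t=t_k\}$, and say $F'(t_k)>0$. In this cube $Z_i$ changes sign on a hyperplane $\{t=\bar t_i\}$ and $z_i$ on a graph $\{t=\zeta_i(x')\}$. Both $\bar t_i$ and $\zeta_i$ tend uniformly to $t_k$. By the mean value theorem,
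$$\ep_iv_i(x',\bar t_i)=z_i(x',\bar t_i)=\big(\bar t_i-\zeta_i(x')\big)\big(F'(t_k)+o(1)\big),$$
uniformly in $x'$. The traces $v_i(\cdot,\bar t_i)$ converge in $L^2$ to $v(\cdot,t_k)$. Thus
\begin{align*}
\frac1{\ep_i}\int\big(W_i(z_i)-W_i(Z_i)\big)\varphi&=\frac{\la_++\la_-+o(1)}{\ep_i}\int\!\!\int_{\zeta_i(x')}^{\bar t_i}\varphi\,dt\,dx'\\
&\longrightarrow\frac{\la_++\la_-}{F'(t_k)}\int(v\varphi)(x',t_k)\,dx'.
\end{align*}
The case $F'(t_k)<0$ is symmetric, and \eqref{meas} follows. Since $\delta_i/\ep_i\to0$, we can divide \eqref{diff} by $\ep_i$ and pass to the limit. So Lemma \ref{Llin} applies to $v$.

With the constants of \eqref{exp}, define $\tilde P_i=(\tilde Z_i,\tilde Y_i)$ from $F_i$ and the parameters
$$\tau_i=e^{\ep_iA_N},\qquad\tilde\nu_i=\frac{(\ep_iA',1)}{|(\ep_iA',1)|},\qquad\tilde s_i=s_i-\ep_iA_0.$$
Then $(\tilde Z_i-Z_i)/\ep_i$ converges uniformly to the explicit part of \eqref{exp}. Hence $(z_i-\tilde Z_i)/\ep_i$ converges in $L^2(B_{1/2})$ to a function that is $O(|x|^5)$. For a fixed small $\theta$, we apply \eqref{cacc} to $(U_i)_{0,2\theta}$ and $(\tilde P_i)_{0,2\theta}$, and get
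$$\limsup_{i\to\infty}\ep_i^{-1}\|(U_i-\tilde P_i)_{0,\theta}\|\le C\theta,$$
with $C$ independent of $\theta$. Choose $\theta\le1/8$ with $C\theta<\theta^\gamma$. Since $\tilde s_i\to0$, all the conclusions hold for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tflat}]
\emph{Step 1: iteration.} Assume the hypotheses of Lemma \ref{Limp} with $s=0$. Recall that $(P_{F,\nu,s})_{0,r}=P_{F^r,\nu,s/r}$, and that rescaling by $r$ reduces $\delta$ by the factor $r^\gamma$. Repeated use of the lemma gives radii $r_0=1$, $\ep_0\le r_{k+1}/r_k\le1/8$, and planar solutions $P^k=P_{F^{\tau_k},\nu_k,s_k}$, such that
$$\|(U-P^k)_{0,r_k}\|\le\ep r_k^\gamma,\qquad|s_k|\le r_k,$$
$$\Big|\log\frac{\tau_{k+1}}{\tau_k}\Big|+|\nu_{k+1}-\nu_k|+\frac{|s_{k+1}-s_k|}{r_k}\le\frac{\ep r_k^\gamma}{\ep_0}.$$
The parameters converge to those of a planar solution $P^\infty$, with $s_\infty=0$. By \eqref{unif}, $\|(P^k-P^\infty)_{0,r_k}\|\le C\ep r_k^\gamma$. Hence
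$$\|(U-P^\infty)_{0,r}\|\le C\ep r^\gamma\quad(0<r\le1),\qquad|\nu_\infty-\nu|\le C\ep.$$

\emph{Step 2: the interface.} Now let $U$ be as in the theorem. We write $o(1)$ for quantities that tend to zero with $\delta_0$, uniformly in $U$ and $F$. By (C), in $B_{3/4}$ the pair $U$ is $o(1)$-close in $C^1$ to $P_{F,e_N,0}$, it vanishes for $x_N<-o(1)$, and $\Sigma\subset\{|x_N|\le o(1)\}$.

Let $x_0\in\Sigma\cap B_{1/2}$. Since the set of profiles depends continuously on $\Lambda$, Step 1 applies to $U_{x_0,1/4}$ with $\ep=o(1)$. We obtain a profile $F_{x_0}$ for $\Lambda(x_0)$ and a unit vector $\nu_{x_0}=e_N+o(1)$ such that
\begin{equation}\label{point}
\|U_{x_0,r}-P_{F^r_{x_0},\nu_{x_0},0}\|\le o(1)\,r^\gamma,\qquad0<r\le1/4.
\end{equation}
The set $\Sigma$ of a planar solution is a hyperplane. So (C) and \eqref{point} imply that, for $x_1\in\Sigma$ with $0<|x_1-x_0|\le1/8$, the quotient
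\begin{equation}\label{cone}
|\nu_{x_0}\cdot(x_1-x_0)|\,/\,|x_1-x_0|
\end{equation}
is $o(1)$, and that it tends to zero as $x_1\to x_0$.

For $|x'|<1/4$, let $g(x')$ be the least $t\ge-1/4$ with $(x',t)\in S$. Then $(x',g(x'))\in\partial K$, so this point lies in $\Sigma$, and $g=o(1)$. By \eqref{cone}, $g$ is Lipschitz and differentiable, and its graph has normal $\nu_{x_0}$ at $x_0$. This gives (c).

Let $x_0,x_1$ be points of the graph with $r=4|x_1-x_0|\le1/4$. By \eqref{point} at both points, the function $Z_0=F^r_{x_0}(\nu_{x_0}\cdot x)$ is within $Cr^\gamma$ in $L^2(B_{1/2})$ of a function of $\nu_{x_1}\cdot x$. Hence, for each unit vector $e\perp\nu_{x_1}$ and each $\varphi\in C^1_c(B_{1/2})$,
$$\Big|\int\varphi\,\partial_eZ_0\Big|\le Cr^\gamma\|\nabla\varphi\|.$$
Take $\varphi=\eta\,(F^r_{x_0})'(\nu_{x_0}\cdot x)$ with a fixed cut-off $\eta$. By compactness of the profiles, $|e\cdot\nu_{x_0}|\le Cr^\gamma$. Thus $|\nu_{x_0}-\nu_{x_1}|\le Cr^\gamma$ and $g\in C^{1,\gamma}$.

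\emph{Step 3: the switching hypersurfaces.} The pairs in \eqref{point} are bounded in $C^{1,1/2}(B_{3/4})$. Interpolating and taking $r=2t$, we find $\gamma_1>0$ such that, for $0<t\le1/8$,
$$\frac{|z(x_0+te_N)-F_{x_0}(\nu_Nt)|}{t^4}+\frac{|\nabla z(x_0+te_N)-F_{x_0}'(\nu_Nt)\,\nu_{x_0}|}{t^3}\le o(1)\,t^{\gamma_1},$$
where $\nu_N=\nu_{x_0}\cdot e_N$. We combine this with \eqref{unif}. Every zero of $t\mapsto z(x_0+te_N)$ in $(0,1/8]$ is simple, and lies within $o(1)t^{1+\gamma_1}$ of a zero of $F_{x_0}(\nu_N\,\cdot)$. Conversely, exactly one lies near each zero of $F_{x_0}(\nu_N\,\cdot)$ in $(0,1/10]$. At these points
\begin{equation}\label{normal}
\nabla z/|\nabla z|=\pm\nu_{x_0}+o(1)\,t^{\gamma_1}.
\end{equation}
Choose a zero $t_*\in[c,1/16]$ of $F$. Near $\{x_N=t_*\}$, the set $\{z=0\}$ is the graph of a function $g_1=t_*+o(1)$. Let $g_2(x')>g_3(x')>\dots$ be the following zeros of $z(x',\cdot)$, counted downwards. They are simple, so each $g_k$ is $C^1$ by the implicit function theorem. This gives (a). The location of the zeros, the relation $t_{k+2}=\kappa t_k$ for $F_{x_0}$, and \eqref{normal} give (b) and $|\nabla g_k|\le1$.
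\end{proof}

\section{Applications to optimal potentials}\label{S4}

Let $\Om$ be bounded, open and connected, and let $0\le\alpha<\beta$. We consider
\begin{equation}\label{pb}
\min\Big\{\int_\Om j(x,u)\,dx:\ -\Delta u+mu=f,\ u\in H^1_0(\Om),\ \alpha\le m\le\beta\Big\}.
\end{equation}
We assume that $f\in C^{0,1}(\overline\Om)$, $f\ge0$, $f\not\equiv0$, that $j(\cdot,0)\in L^1(\Om)$, and that $j(x,\cdot)$ is $C^1$ with
$$\partial_sj(x,s)=q(x,s)\,\big(s-u_d(x)\big).$$
Here $u_d\in C^{2,1}(\overline\Om)$, and $q$ is positive and Lipschitz on bounded subsets of $\overline\Om\times\R$.

By \cite[Theorems 4.1 and 4.2]{BCM}, problem \eqref{pb} has a solution. Moreover, if $\hat m$ is any solution, with state $\hat u$, and if $\hat z\in H^1_0(\Om)$ solves $-\Delta\hat z+\hat m\hat z=\partial_sj(x,\hat u)$, then $\hat m=\beta$ a.e.\ on $\{\hat u\hat z>0\}$ and $\hat m=\alpha$ a.e.\ on $\{\hat u\hat z<0\}$. Since $\hat u>0$ by the strong maximum principle, this reads
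\begin{equation}\label{opt}
\hat m=\beta\ \text{ a.e. on }\{\hat z>0\},\qquad\hat m=\alpha\ \text{ a.e. on }\{\hat z<0\}.
\end{equation}
We set
$$D=\{x\in\Om:\alpha u_d<f+\Delta u_d<\beta u_d\},\qquad m_d=\frac{f+\Delta u_d}{u_d}\ \text{ in }D,$$
and we let $K$ be the interior of $D\cap\{\hat z=0\}$. Flat points refer to the pair $U=(\hat z,u_d-\hat u)$.

\begin{Thm}\label{Tpot}
Let $\hat m$ be a solution of \eqref{pb}.
\begin{itemize}
\item[(i)] The set $\{\alpha<\hat m<\beta\}$ agrees with the open set $K$ up to a null set, and $\hat u=u_d$, $\hat m=m_d$ in $K$. For each ball $B\Subset D$ there is $s>0$ such that $\hat m\in W^{s,1}(B)$.
\item[(ii)] If a ball $B\Subset D$ meets $\partial K$, then $\omega_B(\hat m,h)\ge c\,h|\log h|$ for small $h$. Moreover $\hat m\notin BV(B)$, and both $\{\hat m=\alpha\}$ and $\{\hat m=\beta\}$ have infinite perimeter in $B$.
\item[(iii)] Near a flat point, $\partial K$ is a hypersurface of class $C^{1,\gamma}$ for every $\gamma<1$. On the side opposite to $K$, the potential takes the values $\alpha$ and $\beta$ alternately, on layers bounded by graphs as in Theorem \ref{Tflat}. In a small ball $B$ about the point, $c\,h|\log h|\le\omega_B(\hat m,h)\le C\,h|\log h|$ for small $h$.
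\end{itemize}
\end{Thm}

\begin{Rem}
By (i) and (ii), if $\hat m\in BV_{loc}(D)$, then on each component of $D$ either $\hat m$ is bang-bang or $\hat u\equiv u_d$.
\end{Rem}

The next theorem makes no assumption on the solution. We consider
\begin{equation}\label{pbe}
\min\Big\{\frac12\int_\Om|u-u_d|^2dx:\ -\ep^2\Delta u+mu=f,\ u\in H^1_0(\Om),\ \alpha\le m\le\beta\Big\},
\end{equation}
which takes the form \eqref{pb} when the equation is divided by $\ep^2$.

\begin{Thm}\label{Tglob}
Let $\Om$ be of class $C^2$, with inner unit normal $n$. Let $0<\alpha<\beta$, $f\in C^{0,1}(\overline\Om)$, $u_d\in C^{2,1}(\overline\Om)$, and assume
\begin{equation}\label{margin}
\alpha u_d<f<\beta u_d\quad\text{on }\overline\Om.
\end{equation}
There is $\ep_*>0$ such that, for $\ep<\ep_*$, the unique solution $\hat m$ of \eqref{pbe} has the following form. There are $C^1$ functions
$$0=d_0<d_1<d_2<\dots<d_\infty\le C\ep\quad\text{on }\partial\Om,\qquad d_k\to d_\infty\ \text{ in }C^1(\partial\Om),$$
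such that, for $p\in\partial\Om$ and $k\ge0$,
$$\hat m\big(p+t\,n(p)\big)=\begin{cases}\alpha&\text{if }d_{2k}(p)<t<d_{2k+1}(p),\\ \beta&\text{if }d_{2k+1}(p)<t<d_{2k+2}(p).\end{cases}$$
In the remaining set $K=\Om\setminus\{p+t\,n(p):0<t\le d_\infty(p)\}$ we have $\hat u=u_d$ and $\hat m=(f+\ep^2\Delta u_d)/u_d$. Every point of $\partial K$ is flat, and $\partial K$ is of class $C^{1,\gamma}$ for all $\gamma<1$. Moreover,
\begin{equation}\label{ratio}
\lim_{k\to\infty}\frac{d_\infty(p)-d_k(p)}{d_\infty(p)-d_{k+2}(p)}=\kappa,
\end{equation}
where $\kappa$ corresponds to the value of $(\beta u_d-f-\ep^2\Delta u_d)/(f+\ep^2\Delta u_d-\alpha u_d)$ at $p+d_\infty(p)n(p)$. Finally, extending $\hat m$ by zero, we have for small $h$
$$c_\ep\,h|\log h|\le\omega_{\R^N}(\hat m,h)\le C_\ep\,h|\log h|.$$
In particular $\hat m\in W^{s,1}(\Om)$ for all $s<1$, and $\hat m\notin BV(\Om)$.

The threshold $\ep_*$ depends only on $\Om,\alpha,\beta$, on bounds for the norms of $f,u_d$, and on a lower bound for the gaps in \eqref{margin}.
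\end{Thm}

\begin{Rem}
By the last assertion, for a fixed small $\ep$ the conclusion holds on an open set of data $(f,u_d)$. So the failure of $BV$ regularity cannot be removed by taking the data smooth, analytic or generic.
\end{Rem}

\begin{Rem}\label{open}
Outside the setting of Theorem \ref{Tglob}, we do not know whether flat points are dense in $D\cap\partial K$. Nor do we know whether every $s<1$ is allowed in Theorem \ref{Tpot}(i).
\end{Rem}

\begin{proof}[Proof of Theorem \ref{Tpot}]
By \eqref{opt}, the pair $U=(\hat z,u_d-\hat u)$ satisfies \eqref{sys} in $D$ with
\begin{gather*}
a=q(x,\hat u),\qquad b=\hat m,\qquad w=u_d(\hat m-m_d),\\
\la_+=u_d(\beta-m_d),\qquad\la_-=u_d(m_d-\alpha).
\end{gather*}
The functions $a,\la_\pm$ are positive and locally Lipschitz. So Section \ref{S3} applies on relatively compact open subsets of $D$, with any $\gamma<1$.

At a.e.\ point of $\{\hat z=0\}$, the adjoint equation gives $\hat u=u_d$, and then the state equation gives $\hat mu_d=f+\Delta u_d$. Since $\hat u>0$, a.e.\ point where $\alpha<\hat m<\beta$ lies in $D\cap\{\hat z=0\}=K\cup\Gamma$. By Theorem \ref{Tgen}(i), $\Gamma$ is a null set. On each component of $D\setminus\Gamma$, the potential equals $\alpha$, $\beta$ or $m_d$. Therefore
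\begin{equation}\label{mod}
\omega_B(\hat m,h)\le Ch+C\,|\{x\in B:\dist(x,\Gamma)\le h\}|.
\end{equation}
Theorem \ref{Tgen}(i), on a slightly larger ball, completes the proof of (i).

Near $\overline B$ the function $m_d$ stays away from $\alpha$ and $\beta$. Hence $\omega_B(\hat m,h)\ge c\,\omega_B(1_{\{\pm\hat z>0\}},h)$, and the sets $\{\hat m=\beta\}$, $\{\hat m=\alpha\}$ agree a.e.\ with $\{\hat z>0\}$, $\{\hat z<0\}$. Now (ii) follows from Theorem \ref{Tgen}(ii), applied in a ball that meets $\partial K$ and is compactly contained in $B$.

Part (iii) follows from Theorem \ref{Tflat}, \eqref{upper}, \eqref{mod} and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tglob}]
We normalize the adjoint state by $-\ep^2\Delta\hat z+\hat m\hat z=\hat u-u_d$, which does not affect \eqref{opt}. Since $\alpha>0$, the maximum principle bounds $\hat u$ and $\hat z$ independently of $\ep$. In the variable $x/\ep$, and for small $\ep$, the pair $(\hat z,u_d-\hat u)$ solves \eqref{sys} with $a=1$ and $b=\hat m$, and with $L$ and $\delta$ bounded independently of $\ep$. We fix $\gamma=1/2$. In the compactness arguments below, the data may vary along the sequence within the stated bounds. This gives the assertion on $\ep_*$.

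\emph{Step 1: uniqueness.} Let $H$ be $\R^N$ or a half-space, and let $f_0,u_0$ be constants. We claim that there is at most one bounded pair $(u,z)$, with $u\ge0$, such that
\begin{equation}\label{lim}
-\Delta u+mu=f_0,\quad-\Delta z+mz=u-u_0\quad\text{in }H,\qquad u=z=0\ \text{ on }\partial H,
\end{equation}
for some $m$ with values in $[\alpha,\beta]$ that is related to $z$ as in \eqref{opt}.

Let $\bar u=u_1-u_2$ and $\bar z=z_1-z_2$ be the differences of two such pairs. Since $(m_1-m_2)z_1\ge0\ge(m_1-m_2)z_2$, a direct computation gives
\begin{equation}\label{mono}
\bar z\Delta\bar u-\bar u\Delta\bar z=\bar u^2+(m_1-m_2)(u_2z_1-u_1z_2)\ge\bar u^2.
\end{equation}
Let $\eta=\exp(-\sigma\sqrt{1+|x|^2})$, so that $|\nabla\eta|+|\Delta\eta|\le C\sigma\eta$ for $\sigma\le1$. From $mz=\beta z^+-\alpha z^-$ we get $(m_1z_1-m_2z_2)\bar z\ge\alpha\bar z^2$. For small $\sigma$, testing the equation for $\bar z$ with $\eta\bar z$ then gives
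$$\int_H\eta\,(|\nabla\bar z|^2+\bar z^2)\le C\int_H\eta\bar u^2.$$
By \eqref{mono},
$$\int_H\eta\bar u^2\le\int_H\bar u\,(2\nabla\eta\cdot\nabla\bar z+\bar z\Delta\eta)\le C\sigma\int_H\eta\bar u^2.$$
Taking $\sigma$ small, we get $\bar u=\bar z=0$. The identity \eqref{mono}, with $\ep^2\Delta$ in place of $\Delta$ and integrated over $\Om$, also shows that two solutions of \eqref{pbe} have the same state. Since the state is positive, they coincide.

\emph{Step 2: the interior.} Let $\ep_i\to0$, and let $x_i\in\Om$ satisfy $\dist(x_i,\partial\Om)/\ep_i\to\infty$. Along a subsequence, the pairs $(\hat u,\hat z)(x_i+\ep_i\,\cdot)$ converge locally uniformly to a bounded solution of \eqref{lim} in $\R^N$, with $\alpha u_0<f_0<\beta u_0$. By Step 1 the limit is $(u_0,0)$. Lemma \ref{Lcore}, used at a fixed small scale, shows that $\hat z(x_i)=0$ for large $i$. Consequently there is $R$ such that, for all small $\ep$,
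\begin{equation}\label{core}
\hat z=0\quad\text{in }\{x\in\Om:\dist(x,\partial\Om)\ge R\ep\}.
\end{equation}

\emph{Step 3: the limit at the boundary.} Let $\ep_i\to0$ and $p_i\in\partial\Om$. We rescale by $\ep_i$ about $p_i$, and rotate so that $n(p_i)=e_N$. The rescaled domains converge locally in $C^2$ to $H=\{x_N>0\}$. By the $W^{2,p}$ estimates up to the boundary, a subsequence of the rescaled pairs $(u_i,z_i)$ converges locally in $C^1$, up to the boundary, to a bounded solution $(u,z)$ of \eqref{lim}. By Step 1, this solution depends only on $t=x_N$.

Put $y=u_0-u$ and $U=(z,y)$. By \eqref{core} and $y(0)=u_0>0$, the number $T=\max\supp z$ lies in $(0,R]$. Integrating \eqref{green} over $(t,T)$, we find
$$(yz'-zy')(t)=-\int_t^T(y^2+wz)<0\qquad\text{for }0\le t<T.$$
So all zeros of $z$ in $[0,T)$ are simple, and $z'(0)<0$.

Since $y''$ and $z''$ are bounded, $|y|+|z|\le C(T-t)^2$. The equation $z''=y+mz$ improves this to $|z|\le C(T-t)^4$. Thus $U_{Te_N,r}$ stays bounded as $r\to0$. By (C) and Proposition \ref{Pprof}, it converges along a sequence to a planar solution with $\nu=-e_N$ and $s=0$. Let $U_i$ denote the rescaled pairs $(\hat z,u_d-\hat u)$. We can then fix $r\in(0,T)$ such that, for all large $i$, Theorem \ref{Tflat} applies to $(U_i)_{Te_N,r}$ after a reflection in $x_N$.

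\emph{Step 4: the layers.} For large $i$ we now know $z_i$ in the part of the cylinder $\{|x'|<r/8,\ x_N\le R+1\}$ that lies in the domain.
\begin{itemize}
\item For $x_N\ge T+r/8$ it vanishes, by Lemma \ref{Lcore}.
\item For $T-\delta_0r\le x_N<T+r/8$ it is described by Theorem \ref{Tflat}.
\item For $x_N\le T-\delta_0r$, the $C^1$ convergence shows that $\nabla z_i$ is nonzero and almost vertical at the zeros of $z_i$, and that $z_i<0$ next to the boundary.
\end{itemize}
The normal lines from boundary points $p$ near $p_i$ are almost vertical. Each of them crosses the graph of $g$ once and transversally, at a distance which in the original variables we call $d_\infty(p)$. Before that point, $\hat z$ has only simple zeros $0=d_0(p)<d_1(p)<\dots$ on the line. From some index on, these are the intersections with the successive graphs of the $g_k$. By the implicit function theorem and Theorem \ref{Tflat}(b), the functions $d_k$ and $d_\infty$ are $C^1$ near $p_i$, and $d_k\to d_\infty$ in $C^1$ there. The same statement (b) gives \eqref{ratio} at $p_i$. By (c), the points of the interface are flat.

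The sequences $\ep_i,p_i$ were arbitrary. Hence these properties hold at every $p\in\partial\Om$ once $\ep$ is small. Together with \eqref{core} and \eqref{opt}, they give the stated form of $\hat m$. Theorem \ref{Tpot}(iii) gives the regularity of $\partial K$ and the two bounds on the modulus near $\partial K$. Away from $\partial K$, the potential is Lipschitz except for jumps across finitely many $C^1$ hypersurfaces, so this region contributes $O(h)$.
\end{proof}

\section{Examples}\label{S5}

\noindent{\bf First example.} In any bounded $C^2$ domain, take the constant data
$$f=1,\qquad j(x,u)=\tfrac12|u-s_0|^2,\qquad\frac1{2s_0}\le m\le\frac3{2s_0}.$$
These are the source and the cost of the first numerical experiment in \cite{BCM}, with pointwise bounds in place of the penalization. Replacing $u$ by $u/s_0$ and $m$ by $s_0m$, we obtain \eqref{pbe} with $\ep^2=s_0$, $f=u_d=1$, $\alpha=1/2$ and $\beta=3/2$.

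For small $s_0>0$, Theorem \ref{Tglob} applies. The optimal potential equals $1/s_0$ in an inner region, which is surrounded by infinitely many shells where it takes the two extreme values alternately. Here $\la_+=\la_-$, and $\sqrt\kappa\approx4.13$ is Fuller's classical ratio \cite{Ful,ZB}. All the hypotheses of \cite[Theorem 4.7]{BCM} hold, so $\hat m\hat u\hat z\in BV(\Om)$, while $\hat m\notin BV(\Om)$. The factor $\hat u\hat z$ in that theorem therefore cannot be dropped.

\medskip\noindent{\bf Second example.} The failure of $BV$ regularity in \eqref{pbe} requires neither $\alpha>0$ nor a smooth boundary. Assume \eqref{margin} with $\alpha\ge0$, in a bounded connected open set. For small $\ep$, the potential $m_d=(f+\ep^2\Delta u_d)/u_d$ takes its values in a fixed compact subset of $(\alpha,\beta)$. Let $u^*$ be its state, and put $e=u_d-u^*$ and $y=u_d-\hat u$.

The function $e$ minimizes $\int_\Om(\ep^2|\nabla e|^2+m_de^2)$ in $u_d+H^1_0(\Om)$. So $e\to0$ in $L^2(\Om)$ as $\ep\to0$. Being nonnegative and subharmonic, it also tends to zero locally uniformly. Testing the equation for $u^*-\hat u$ with $\hat z$, normalized as in the proof of Theorem \ref{Tglob}, we get
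$$\int_\Om y^2+\int_\Om u^*(\hat m-m_d)\,\hat z=\int_\Om ye.$$
By \eqref{opt}, it follows that $\int_B(y^2+|\hat z|)\to0$ on a fixed ball $B\Subset\Om$. The mean of $y^2+|\hat z|$ then tends to zero on suitable balls of radius $\ep$. After rescaling, the interior estimate for $\Delta z=y+mz$ and Lemma \ref{Lcore} show that $K\ne\emptyset$ for small $\ep$. On the other hand $K\ne\Om$, because $u_d\notin H^1_0(\Om)$. Since $D=\Om$, Theorem \ref{Tpot}(ii) gives $\hat m\notin BV_{loc}(\Om)$.

\medskip\noindent{\bf Third example.} Section \ref{S3} also covers the standard linear problem in which the control is the source:
$$\min\Big\{\frac12\int_\Om|u-u_d|^2dx:\ -\Delta u=m,\ u\in H^1_0(\Om),\ \alpha\le m\le\beta\Big\},\qquad u_d\in C^{2,1}(\overline\Om).$$
Let $\hat z\in H^1_0(\Om)$ solve $\Delta\hat z=\hat u-u_d$. The first order optimality condition is again \eqref{opt}. In $D=\{\alpha<-\Delta u_d<\beta\}$, the pair $(\hat z,\hat u-u_d)$ solves \eqref{sys} with
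$$a=1,\qquad b=0,\qquad\la_+=\beta+\Delta u_d,\qquad\la_-=-\Delta u_d-\alpha.$$
Hence Theorem \ref{Tpot} holds for the optimal source, with $m_d=-\Delta u_d$ and the same proof.

\end{document}
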